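\documentclass[12pt]{article}
\usepackage{amsfonts, amssymb, amsmath}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\Hl}{\mathcal H^1}
\newcommand{\bp}{\mathbf p}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\capa}{\operatorname{Cap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\code}{\operatorname{code}}

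\begin{document}

\title{Analytic capacity, Cauchy capacity and the capacitability of Suslin sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The analytic capacity $\ga(E)$ of a plane set measures the size of the bounded analytic functions whose singularities lie in a compact subset of $E$. We prove that every bounded Suslin set is capacitable for $\ga$, that outer analytic capacity is a Choquet capacity, and that $\ga$ is equal to the Cauchy capacity. The last statement answers a question of Murai. We first use Calder\'on-Zygmund theory on non-homogeneous spaces to prove capacitability up to a constant for the capacity attached to an antisymmetric kernel in $\R^d$. We then show that for the Cauchy kernel the constant can be removed.

\medskip
\noindent{\it {\rm 2020} Mathematics Subject Classification:} 30C85, 42B20, 28A12.

\noindent{\it Key words:} analytic capacity, Cauchy capacity, Choquet capacity, non-homogeneous spaces, Calder\'on-Zygmund operator.
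\end{abstract}

\tableofcontents

\section{Introduction}

Analytic capacity was introduced by Ahlfors \cite{A} to study removable singularities, and Vitushkin \cite{Vi} made it the basic tool of rational approximation. It has also been a main motivation for the study of singular integrals without the doubling condition. For a compact set $K\subset\C$ it is defined by
$$
\ga(K)=\sup\{|f'(\infty)|:\ f\ \text{analytic on}\ \C\setminus K,\ |f|\le1,\ f(\infty)=0\},
$$
where $f'(\infty)=\lim_{z\to\infty}z(f(z)-f(\infty))$. The \emph{Cauchy capacity} $\ga_c(K)$ is the same supremum taken only over the Cauchy transforms
$$
\cC\nu(z)=\int\frac{d\nu(w)}{z-w}
$$
of complex measures $\nu$ on $K$. For an arbitrary set $E$, one defines $\ga(E)$ and $\ga_c(E)$ as suprema over compact subsets. The \emph{outer analytic capacity} is
$$
\ga^*(E)=\inf\{\ga(U):\ U\supset E,\ U\ \text{open}\},
$$
and $E$ is called \emph{capacitable} if $\ga^*(E)=\ga(E)$. Compact sets are capacitable by a normal family argument.

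The behaviour of $\ga$ as a set function has been studied for a long time, see \cite{Vi}, \cite{Da2}, \cite{Ga} and \cite{T4}. The deepest result is the theorem of Tolsa \cite{T2} that $\ga$ is comparable to the capacity $\ga_+$ defined with positive measures. It implies that $\ga$ is countably semiadditive. To the best of our knowledge the following three questions have remained open.
\begin{enumerate}[(A)]
\item Is every bounded Borel set capacitable?
\item If compact sets $K_j$ increase to a compact set $K$, does $\ga(K_j)$ tend to $\ga(K)$?
\item Is $\ga(K)=\ga_c(K)$ for every compact set $K$?
\end{enumerate}
Tolsa's theorem answers (B) and (C) up to a multiplicative constant. Equality in (C) is classical for sets of finite length. It was obtained for larger classes of sets by Havinson and by Younsi; see \cite{Y} for these results and for the question, which is due to Murai. For (A) we know of no earlier result even up to a constant. Indeed, \cite{T2} shows that $\ga$ is comparable to a supremum of measures, and a supremum of measures need not be outer regular on Borel sets.

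In this article we answer all three questions. Recall that Suslin (or analytic) sets include the Borel sets and are measurable for every finite Borel measure. Our results are the following:
\begin{enumerate}[(i)]
\item Every bounded Suslin set is capacitable for $\ga$, see Theorem \ref{main}.
\item Analytic capacity and Cauchy capacity are equal, see Theorem \ref{main}.
\item $\ga^*$ is a Choquet capacity, and in particular (B) holds, see Corollary \ref{choquet}.
\item For the capacity attached to an antisymmetric Calder\'on-Zygmund kernel in $\R^d$, bounded Suslin sets are capacitable up to a constant, see Theorem \ref{outer}. This applies to Lipschitz harmonic capacity.
\end{enumerate}

Let us comment on the methods and on their sources. We start from the principle used by Bui and Duong \cite{BD}, following \cite{NTV1} and \cite{T1}: for a measure with polynomial growth it is enough to work with well chosen balls, since the growth condition controls the scales in between. This yields a Calder\'on-Zygmund decomposition, the weak type $(1,1)$ estimate and a Cotlar inequality, with no doubling constant in the bounds. Combined with the duality argument of Davie and \O ksendal \cite{DO}, these estimates let us delete part of a measure and then restore a pointwise bound for its singular integral.

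We delete thin strips, as in \cite{NTV2}, and obtain a measure on a Cantor set adapted to it. The main new point is that such measures can be cut and pasted infinitely often without losing the pointwise bound, provided that the data of \emph{three consecutive generations} are matched at each cut (Proposition \ref{paste}). This reduces (iv) to a capacitability lemma on trees, of a type known in gambling theory \cite{MPS}. The use of a game for a covering problem of this kind was suggested by an argument announced by A.~M\'ath\'e for purely unrectifiable sets.

To remove the constant we use Vitushkin's approximation scheme and the device of taking high powers, which goes back to Davie \cite{Da1}; see also \cite{GG}. Those papers approximate by continuous functions. Our approximants may jump across rectifiable curves, and on such curves the power argument fails. There we use jump formulas, in the spirit of \cite{ARS}, together with a second application of the dual form of the weak type estimate (Lemma \ref{sides}).

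\section{Singular integrals, capacities and Cauchy transforms}

\subsection{Calder\'on-Zygmund operators on non-homogeneous spaces}

Let $0<s\le d$. Let $k(x,y)$ be an $\R^N$-valued kernel on $\R^d$, of class $C^1$ off the diagonal, such that
\begin{equation}\label{kernel}
k(x,y)=-k(y,x),\qquad |k(x,y)|+|x-y|\,|\nabla_yk(x,y)|\le C_k|x-y|^{-s}.
\end{equation}
For $\ep>0$ we use the Lipschitz truncations
$$
k_\ep(x,y)=k(x,y)\min\{1,(|x-y|/\ep-1)_+\},\qquad T_\ep\nu(x)=\int k_\ep(x,y)\,d\nu(y).
$$
A compactly supported positive measure $\mu$ is called \emph{admissible} if
\begin{equation}\label{growth}
\mu(B(x,r))\le r^s\quad\text{for all}\ x\in\R^d,\ r>0,
\end{equation}
and $f\mapsto T_\ep(f\mu)$ has norm at most $1$ on $L^2(\mu)$ for every $\ep$. Restrictions of admissible measures are admissible. We set
$$
\capa(E)=\sup\{\|\mu\|:\ \mu\ \text{admissible},\ \supp\mu\subset E\},
$$
and we let $\capa^*(E)$ be the infimum of $\capa(U)$ over open sets $U\supset E$. Constants denoted by $C$ depend only on $d,s,N,C_k$, and $a\lesssim b$ means $a\le Cb$.

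We shall use the following known results.

\begin{thm}\label{CZ}
Let $\mu$ have compact support and satisfy {\rm(\ref{growth})}. Fix $\ep>0$ and put $Sf=T_\ep(f\mu)$.
\begin{enumerate}[(a)]
\item If $S$ has norm at most $1$ on $L^2(\mu)$, then $S$ and its adjoint are of weak type $(1,1)$ with constant $C$. Moreover, the maximal truncation $S_*$ of $S$ satisfies
$$
\|S_*f\|_{L^\infty(\mu)}\le C\big(\|Sf\|_{L^\infty(\mu)}+\|f\|_{L^\infty(\mu)}\big).
$$
\item The norm of $S$ on $L^2(\mu)$ is at most $C(1+\|S1\|_{L^\infty(\mu)})$.
\end{enumerate}
\end{thm}
Part (a) follows from the weak type estimate and the Cotlar inequality, see \cite[Section 6]{BD} and \cite{NTV1}. Part (b) is the $T1$ theorem for antisymmetric kernels \cite{NTV2}.

The next lemma is the dual form of the weak type estimate, as in \cite{DO}.

\begin{lem}\label{dual}
Let $\mu$ be a Radon measure and let $S:L^2(\mu)\to L^2(\mu;\R^N)$ be bounded. Assume that its adjoint $S^*$ is of weak type $(1,1)$ with constant $M$. If $0<\mu(F)<\infty$ and $0<\tau<1$, then there is a function $h$ with
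$$
0\le h\le\chi_F,\qquad \int h\,d\mu\ge(1-\tau)\mu(F),\qquad \|Sh\|_{L^\infty(\mu)}\le M/\tau .
$$
\end{lem}
\emph{Proof:} The functions with the first two properties form a weakly compact convex set $\mathcal G\subset L^2(\mu)$. Let $v\in L^1\cap L^2$ with $\|v\|_1\le1$. The characteristic function $h$ of the set $\{x\in F:|S^*v(x)|\le M/(\tau\mu(F))\}$ belongs to $\mathcal G$, and $\langle Sh,v\rangle\le M/\tau$. By the minimax theorem, a single $h\in\mathcal G$ satisfies this inequality for all such $v$. This completes the proof.

\begin{lem}\label{pointwise}
There is a constant $A_0$ with the following property. For every admissible $\mu$ there is $h$ with $0\le h\le1$ and $\int h\,d\mu\ge\|\mu\|/2$ such that $|T_\de(h\mu)|\le A_0$ on $\supp\mu$ for all $\de>0$.
\end{lem}
\emph{Proof:} Apply Lemma \ref{dual} with $\tau=1/2$ to the operator $S$ of Theorem \ref{CZ}, and call the resulting function $h_\ep$. If $\de\ge2\ep$, then $T_\de(h_\ep\mu)$ is an average of sharp truncations of $Sh_\ep$. By Theorem \ref{CZ}(a) it is bounded by a constant $A_0$ almost everywhere, and by continuity everywhere on $\supp\mu$. Any weak-$*$ limit $h$ of the $h_\ep$, as $\ep\to0$, has the required properties.

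\subsection{Analytic capacity}

In the plane we always take $s=1$ and $k(z,w)=1/(z-w)$. We write $\DD$ for the open unit disc, $dA$ for area and $\Hl$ for length. Functions in $L^\infty(\C)$ are taken modulo sets of zero area, and we use the continuous representative on any open set where there is one.

Put $D=\pi^{-1}\bar\partial$, so that $D\cC\nu=\nu$. If $Dg$ has compact support and $g(\infty)=0$, then near infinity
$$
g(z)=\sum_{n\ge0}\langle Dg,(\cdot-w)^n\rangle\,(z-w)^{-n-1}.
$$
In particular $g'(\infty)=\langle Dg,1\rangle$. The capacity $\ga_+(K)$ is the supremum of $\|\sigma\|$ over the positive measures $\sigma$ on $K$ with $\|\cC\sigma\|_{L^\infty(\C)}\le1$. By a Lipschitz graph we mean any rotation of the graph of a Lipschitz function on $\R$.

\begin{thm}\label{Tolsa}
Let $K\subset\C$ be compact and let $\mu$ be an admissible measure on $K$.
\begin{enumerate}[(a)]
\item $\ga(K)\approx\ga_+(K)\approx\capa(K)$.
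\item If $\sup_z\mu(B(z,r))/r\to0$ as $r\to0$, then there is a positive measure $\sigma$ on $K$ with $\|\sigma\|\gtrsim\|\mu\|$ such that $\cC\sigma$ agrees a.e.\ with a continuous function on $\C$ bounded by $1$.
\item The restriction of $\mu$ to $\{z:\limsup_{r\to0}\mu(B(z,r))/r>0\}$ is carried by countably many Lipschitz graphs.
\end{enumerate}
\end{thm}
Parts (a) and (b) are due to Tolsa, see \cite{T2} and \cite{T3}. Part (c) follows from the theorem of David and L\'eger \cite{L}, because admissible measures have finite Menger curvature; see \cite[Chapters 7 and 8]{T4}.

We also need three classical estimates.

\begin{lem}\label{elem}
Let $|g|\le1$, let $g$ be analytic off a compact set $K$, and let $g(\infty)=0$. Let $\Delta$ be a disc of radius $r$. Then
\begin{enumerate}[(a)]
\item $|g(z)|\le2\ga(K)/\dist(z,K)$ for $z\notin K$;
\item $\int_\Delta|g|\,dA\lesssim r\ga(K)$;
\item $|\langle Dg,\phi\rangle|\lesssim r\|\nabla\phi\|_\infty\,\ga(K\cap\supp\phi)$ for $\phi\in C_c^\infty(\Delta)$.
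\end{enumerate}
In particular, if $K\subset B(w,r)$, then $|\langle Dg,z-w\rangle|\lesssim r\ga(K)$.
\end{lem}
\emph{Proof:} For (a), apply the definition of $\ga$ to $(g(\cdot)-g(z))/(\cdot-z)$. For (b), apply it to $g\,\cC(\phi\,dA)-\cC(g\phi\,dA)$, where $\phi\in C_c^\infty(\Delta)$ and $|\phi|\le1$. This function is analytic off $K$, is bounded by $Cr$, and has derivative $-\int g\phi\,dA$ at infinity. For (c), apply it to $\cC(\phi Dg)=\phi g-\cC(gD\phi\,dA)$.

\subsection{Boundary values on Lipschitz graphs}

Let $\Gamma$ be a Lipschitz graph, oriented so that $\Omega_+$ lies on its left and $\Omega_-$ on its right. We say that $u$ has the limits $u_\pm(\zeta)$ at $\zeta\in\Gamma$ if
$$
r^{-2}\int_{B(\zeta,r)\cap\Omega_\pm}|u-u_\pm(\zeta)|\,dA\to0\quad\text{as}\ r\to0 .
$$
At a point with a tangent, these limits depend only on the oriented tangent line. We recall that for a finite complex measure $\nu$ the principal value of $\cC\nu$ exists $\Hl$-a.e.\ on $\Gamma$, see \cite{CMM} and \cite[Chapter 8]{T4}. The Plemelj formula takes the following form.

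\begin{lem}\label{jump}
Let $\nu$ be a complex measure with compact support. Let $\theta$ be the density of its absolutely continuous part with respect to $\Hl|_\Gamma$, and let $e$ be the unit tangent of $\Gamma$. Then, $\Hl$-a.e.\ on $\Gamma$,
$$
(\cC\nu)_\pm={\rm p.v.}\,\cC\nu\mp i\pi\theta\bar e .
$$
In particular $|(\cC\nu)_+-(\cC\nu)_-|=2\pi|\theta|$.
\end{lem}
\emph{Proof:} Put $\nu_r(Y)=\nu(\zeta+rY)/r$. At almost every $\zeta$ the principal value exists, $|\nu|(B(\zeta,r))\le C_\zeta r$ for all $r$, and $\nu_r$ and $|\nu_r|$ converge weakly to $\theta(\zeta)\Hl|_{\R e}$ and $|\theta(\zeta)|\Hl|_{\R e}$. For $|z|<1$ and $M>2$,
$$
\cC\nu(\zeta+rz)=\cC(\nu_r|_{B(0,M)})(z)+\int_{|w-\zeta|\ge Mr}\frac{d\nu(w)}{\zeta-w}+O(C_\zeta/M).
$$
As $r\to0$ the first term converges in $L^1(\DD)$ to the Cauchy transform of $\theta(\zeta)\Hl$ on the segment $[-Me,Me]$. On the two half discs this equals $\mp i\pi\theta(\zeta)\bar e+O(|\theta(\zeta)|/M)$. Letting $M\to\infty$ completes the proof.

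\medskip

The next lemma says that the two sides of a set of positive length are independent, with no loss in the norm.

\begin{lem}\label{sides}
Let $K\subset\Gamma$ be compact with $\Hl(K)>0$. Let $a\ne b$ be points of the unit circle and let $\sigma>0$. Then there is a function $g$, analytic off $K$, such that $|g|\le1$, $Dg$ is a measure, and
$$
|g_+-a|<\sigma,\qquad|g_--b|<\sigma
$$
on a subset of $K$ of positive length.
\end{lem}
\emph{Proof:} Let $\ep>0$ be small. By Egorov's theorem, $K$ has a compact subset of positive length all of whose chords are nearly parallel. We replace $K$ by this subset and rotate. We may then assume that $\Gamma=\{x+i\alpha(x)\}$ with $\|\alpha'\|_\infty\le\ep$, since at almost every point of $K$ the old and new graphs have the same oriented tangent. Let $F$ be the projection of $K$ to $\R$. For real $h$ put
$$
C_\alpha h(x)={\rm p.v.}\int\frac{h(y)\,dy}{x-y+i(\alpha(x)-\alpha(y))},\qquad Sh={\rm Im}\,C_\alpha h .
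$$
The operator $C_0$ is real, and $\|C_\alpha-C_0\|_{L^2\to L^2}\lesssim\ep$ by the commutator expansion \cite{CMM}. So the $L^2$ norm of $S$ is $O(\ep)$, and so are the standard constants of its kernel. Hence $S^*$ is of weak type $(1,1)$ with constant $C\ep$. Lemma \ref{dual} with $\tau=\sqrt\ep$ gives $h$ such that $0\le h\le\chi_F$, $\|Sh\|_\infty\lesssim\sqrt\ep$, and $h\ge1-\sqrt\ep$ on a set $F'\subset F$ of positive measure.

The function
$$
H(z)=\int\frac{h(y)\,dy}{z-y-i\alpha(y)}
$$
is analytic off $K$ and has the boundary values $H_\pm=C_\alpha h\mp i\pi h/(1+i\alpha')$. Thus $|{\rm Im}\,H_\pm|\le\pi+C\sqrt\ep$ almost everywhere. Since $H$ lies in the Hardy spaces $H^2(\Omega_\pm)$, it is the Poisson integral of its boundary values \cite{Kn}. Therefore $|{\rm Im}\,H|<\pi':=\pi+2C\sqrt\ep$ on $\C\setminus K$.

Choose $x_0\in\R$ so that $|{\rm Re}\,C_\alpha h-x_0|<\ep$ on a subset of $F'$ of positive measure. There we have $(H_\pm-x_0)/\pi'=\mp i+O(\sqrt\ep)$. Let $\Phi$ be a conformal map of the strip $\{|{\rm Im}\,\xi|<1\}$ onto $\DD$ with $\Phi(-i)=a$ and $\Phi(i)=b$. It does not depend on $\ep$. If $\ep$ is small enough, then $g=\Phi((H-x_0)/\pi')$ has the required boundary values. Finally, $Dg$ is a measure because $g$ is bounded and analytic off a compact set of finite length \cite{Ga}. This completes the proof.

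\section{Outer regularity of Calder\'on-Zygmund capacities}

In this section $k$ is any kernel satisfying (\ref{kernel}). Our aim is the following result.

\begin{thm}\label{outer}
Every bounded Suslin set $E\subset\R^d$ satisfies $\capa^*(E)\le C\capa(E)$.
\end{thm}

\subsection{A capacitability lemma on trees}

Consider a rooted tree in which every node has finitely many children, and at least one. Its infinite branches form a compact metrizable space $\mathcal B$. We write $[t]$ for the set of branches through a node $t$.

Suppose that each node $t$ carries a non-empty finite set $\mathcal P_t$ of probability vectors on its children. A \emph{policy} $\bp$ is a choice of one vector of $\mathcal P_t$ for each $t$. It defines a random branch, whose law we denote by $\PP_\bp$. The next lemma is a finite case of a result in gambling theory \cite{MPS}. We include a proof.

\begin{lem}\label{tree}
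For every Suslin set $Y\subset\mathcal B$,
$$
\inf_{O\supset Y\ {\rm open}}\ \sup_\bp\PP_\bp(O)=\sup_\bp\PP_\bp(Y).
$$
\end{lem}
\emph{Proof:} For an arbitrary set $Y$ let $c(Y)$ denote the left-hand side. Define $c_t(Y)$ in the same way for the random branch started at $t$. These set functions are monotone and countably subadditive. Policies and open sets can be chosen independently in disjoint subtrees, so
\begin{equation}\label{bellman}
c_t(Y)=\max_{p\in\mathcal P_t}\sum_{t'}p(t')c_{t'}(Y),
\end{equation}
where $t'$ runs over the children of $t$.

We first claim that $\beta:=\sup_tc_t(Z)<1$ implies $\beta=0$. Fix $t$ and $\ep>0$. Cover $Z\cap[t]$ by an open subset of $[t]$ with $c_t$ less than $\beta+\ep$, and write this open set as a disjoint union of sets $[t_i]$. Cover each $Z\cap[t_i]$ by an open set $O_i\subset[t_i]$ with $c_{t_i}(O_i)<\beta+\ep$. Then $c_t(\bigcup_iO_i)\le(\beta+\ep)^2$. Hence $\beta\le\beta^2$, and the claim follows.

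Now let $Y_n\uparrow Y$ and put $v(t)=\lim_nc_t(Y_n)$. By (\ref{bellman}), $v$ is a non-negative supermartingale under every policy. Fix $\theta\in(0,1)$ and let $O$ be the union of the sets $[t]$ with $v(t)>\theta$. The maximal inequality gives $c(O)\le\theta^{-1}\lim_nc(Y_n)$. Also $c_t(Y_n\setminus O)\le\theta$ for every $t$, so $c(Y_n\setminus O)=0$ by the claim. By subadditivity $c(Y)\le c(O)$. Letting $\theta\to1$ we get $c(Y)=\lim_nc(Y_n)$.

By its definition, $c$ is continuous along decreasing sequences of compact sets. Choquet's theorem \cite[Theorem 30.13]{Ke} now shows that, for Suslin $Y$, $c(Y)$ is the supremum of $c(Z)$ over the compact sets $Z\subset Y$.

For such a $Z$ take clopen sets $O_n\downarrow Z$. The policies form a compact space, on which the functions $\bp\mapsto\PP_\bp(O_n)$ are continuous and decrease with $n$. Hence $c(Z)\le\inf_n\max_\bp\PP_\bp(O_n)=\max_\bp\PP_\bp(Z)$. Thus $c(Y)\le\sup_\bp\PP_\bp(Y)$, and the reverse inequality is obvious.

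\subsection{Separated measures and their codes}

Fix a small constant $\de_1>0$, depending only on $d$ and $s$, and put $\de_{j+1}=\de_j^{2s+3}$.

\begin{defn}
A \emph{scheme} consists of a non-empty compact set $F\subset[0,1]^d$, a positive measure $\mu$ on $F$, and successively finer partitions $\cF_0=\{F\},\cF_1,\cF_2,\dots$ of $F$ into non-empty compact \emph{pieces}, such that:
\begin{enumerate}[(i)]
\item for $j\ge1$ the pieces of $\cF_j$ have diameter at most $\de_j$ and mutual distances at least $\de_j^2$;
\item $\mu$ satisfies {\rm(\ref{growth})}, and $|T_\ep\mu|\le A_0$ on $F$ for all $\ep>0$.
\end{enumerate}
\end{defn}

\begin{lem}\label{scheme}
If $F_0\subset[0,1]^d$ is compact and $\capa(F_0)>0$, then there is a scheme with $F\subset F_0$ and $\|\mu\|\ge\capa(F_0)/8$.
\end{lem}
\emph{Proof:} Take an admissible measure $\mu_0$ on $F_0$ with $\|\mu_0\|\ge\capa(F_0)/2$. For each $j\ge1$ consider the translates of a grid of cubes of side $\de_j/\sqrt d$. On average, the open $\de_j^2/2$-neighbourhood of the faces has measure at most $d^{3/2}\de_j\|\mu_0\|$. Choose a translate with this bound, and delete these neighbourhoods for all $j$. The remaining measure $\mu_1$ is admissible, and $\|\mu_1\|\ge\|\mu_0\|/2$ because $\de_1$ is small.

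Let $F=\supp\mu_1$, and let $\cF_j$ be the partition of $F$ generated by the first $j$ grids. Finally put $\mu=h\mu_1$, where $h$ is given by Lemma \ref{pointwise}. This completes the proof.

\medskip

We now describe each generation of a scheme by finitely many data. Let $n_j$ be the number of points of $\de_j^3\Z^d$ in $[-1,2]^d$. Choose $\kappa_j>0$ such that
$$
n_1\cdots n_j\,\kappa_j\le\de_j,\qquad 2n_{j+1}\kappa_{j+1}\le\kappa_j .
$$
For $j\ge1$ give each piece $P\in\cF_j$ a \emph{label} $\lab(P)=(z(P),a(P))$, where
$$
z(P)\in\de_j^3\Z^d,\qquad\dist(z(P),P)\le\sqrt d\,\de_j^3,
$$
$$
a(P)\in\kappa_j\Z,\qquad \mu(P)+\kappa_j\le a(P)<\mu(P)+2\kappa_j .
$$
Only finitely many labels can occur in each generation. Within one scheme, different pieces of $\cF_j$ have different points $z(P)$. Summing over the children $P'$ of $P$, we obtain
\begin{equation}\label{leak}
0\le a(P)-\sum_{P'}a(P')\le2\kappa_j .
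\end{equation}
We also put $a(F)=a_0:=d^{s/2}+2$. Then the first inequality in (\ref{leak}) holds for $P=F$ too.

The \emph{code} of a piece $P$, denoted by $\code(P)$, is the set of labels of its children, each accompanied by the set of labels of its own children.

We define a tree as follows. A \emph{live node} of level $j$ is a sequence
$$
t=\big(\code(P_0),\lab(P_1),\code(P_1),\dots,\code(P_{j-1}),\lab(P_j)\big)
$$
which arises from a chain $P_0\supset\dots\supset P_j$, $P_i\in\cF_i$, in some scheme. Such a scheme and chain is called a \emph{witness} of $t$. We write $z(t)=z(P_j)$ and $a(t)=a(P_j)$. The root is the empty sequence. The children of $t$ are the live nodes of level $j+1$ extending $t$, and one \emph{dead} node. A dead node has a single child, which is also dead.

Each value $q$ which $\code(P_j)$ takes for some witness of $t$ defines one vector in $\mathcal P_t$. This vector gives probability $a(P')/a(t)$ to the node $(t,q,\lab(P'))$, for each child $P'$ listed in $q$, and gives the remaining probability to the dead node. By (\ref{leak}) it is a probability vector.

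Let $X\subset\mathcal B$ be the compact set of branches without dead nodes. Along a branch $(t_j)\in X$ we have $|z(t_{j+1})-z(t_j)|\le2\de_j$. Thus $\Pi((t_j))=\lim_jz(t_j)$ defines a continuous map $\Pi:X\to\R^d$, and
\begin{equation}\label{position}
|\Pi-z(t)|\le3\de_j\quad\text{on}\ X\cap[t]\ \text{for}\ t\ \text{of level}\ j\ge1 .
\end{equation}
To a policy $\bp$ we attach the measure
$$
\mu_\bp=a_0\,\Pi_*(\PP_\bp|_X).
$$
Call a live node \emph{reached} if $\PP_\bp([t])>0$. In that case $a_0\PP_\bp([t])=a(t)$. There are at most $n_1\cdots n_j$ reached nodes of level $j$. So (\ref{leak}) gives
\begin{equation}\label{loss}
\sum_{t\ \text{reached, of level}\ j}\big|a(t)-a_0\PP_\bp(X\cap[t])\big|\le\sum_{i\ge j}2\de_i\le4\de_j .
\end{equation}

The measure $\mu$ of any scheme is of the form $\mu_\bp$. Indeed, a node has at most one witness in the given scheme, and we let $\bp$ select the code of that witness when it exists. For continuous $\Phi$, both $\int\Phi\,d\mu$ and $\int\Phi\,d\mu_\bp$ are then the limit of $\sum_{P\in\cF_j}a(P)\Phi(z(P))$.

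\subsection{Pasting of measures}

A general policy uses different schemes at different nodes. The next proposition shows that this does no harm.

\begin{prop}\label{paste}
For every policy $\bp$, the measure $C^{-1}\mu_\bp$ is admissible.
\end{prop}
\emph{Proof:} Let $x\in\supp\mu_\bp$. By compactness, $x=\Pi((t_j))$ for some branch all of whose nodes are reached. Fix $J\ge1$. Take a witness of $t_J$, with measure $\mu$ and chain $P_0\supset\dots\supset P_J$, and take a point $x'\in P_J$. Then $|x-x'|\le5\de_J$.

For $1\le j\le J$ let $\mu^j=\mu|_{P_{j-1}\setminus P_j}$, and let $\mu_\bp^j$ be the part of $\mu_\bp$ which comes from the branches in $[t_{j-1}]\setminus[t_j]$.

Since $t_j$ is reached, the code selected by $\bp$ at $t_{j-1}$ is $\code(P_{j-1})$. This code is recorded in every reached child of $t_{j-1}$. Hence, whatever $\bp$ selects at such a child, the labels of the next generation are those listed in $\code(P_{j-1})$. It follows that the reached nodes of level $j+1$ which descend from $t_{j-1}$ but not from $t_j$ correspond bijectively, with the same labels, to the pieces $P\in\cF_{j+1}$ contained in $P_{j-1}\setminus P_j$.

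Let $\lambda_j$ be the measure which puts mass $a(P)$ at $z(P)$ for each of these pieces. By (\ref{position}), (\ref{loss}) and the definition of labels, each of $\mu^j$ and $\mu_\bp^j$ is obtained from $\lambda_j$ by removing total mass at most $4\de_{j+1}$ and moving the rest within the balls $B(z(P),3\de_{j+1})$. Since $x'\in P_j$, these balls are at distance at least $\de_j^2/2$ from $x'$.

Let $\Phi$ be a bounded Lipschitz function with
$$
|\Phi(y)|+|y-x'|\,|\nabla\Phi(y)|\lesssim|y-x'|^{-s}.
$$
The previous paragraph gives
$$
\Big|\int\Phi\,d(\mu_\bp^j-\mu^j)\Big|\lesssim\de_j^{-2s-2}\de_{j+1}=\de_j .
$$
The remaining parts of $\mu$ and $\mu_\bp$ have mass at most $a(P_J)\le\de_J^s+2\de_J$. Therefore
\begin{equation}\label{compare}
\Big|\int\Phi\,d\mu_\bp-\int\Phi\,d\mu\Big|\le C+2(\de_J^s+2\de_J)\|\Phi\|_\infty .
\end{equation}

We apply (\ref{compare}) to
$$
\Phi(y)=k_\ep(x',y)\qquad\text{and}\qquad\Phi(y)=r^{-s}\min\{1,(3-|y-x'|/r)_+\}.
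$$
In both cases $|\int\Phi\,d\mu|\le C$, by the definition of a scheme. Letting $J\to\infty$ with $\ep$ and $r$ fixed, we find that $|T_\ep\mu_\bp(x)|\le C$ and $\mu_\bp(B(x,r))\le Cr^s$. These bounds hold for all $x\in\supp\mu_\bp$, so Theorem \ref{CZ}(b) completes the proof.

\medskip

\emph{Proof of Theorem \ref{outer}:} Condition (\ref{kernel}) is preserved by translations and by the scaling $k\mapsto r^sk(r\cdot,r\cdot)$. So we may assume that $E\subset(0,1)^d$. The set $Y=\Pi^{-1}(E)$ is Suslin. By Proposition \ref{paste} and inner regularity,
$$
a_0\PP_\bp(Y)=\mu_\bp(E)\le C\capa(E)\quad\text{for every}\ \bp .
$$
Given $\ep>0$, Lemma \ref{tree} provides an open set $O\supset Y$ with $a_0\PP_\bp(O)\le C\capa(E)+\ep$ for every $\bp$. The set
$$
U=(0,1)^d\setminus\Pi(X\setminus O)
$$
is open, contains $E$, and satisfies $\Pi^{-1}(U)\subset O$.

Let $F_0\subset U$ be compact with $\capa(F_0)>0$, and write the measure of Lemma \ref{scheme} as $\mu_\bp$. Then
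$$
\capa(F_0)\le8\mu_\bp(U)\le8a_0\PP_\bp(O)\le8(C\capa(E)+\ep).
$$
Taking the supremum over $F_0$ and letting $\ep\to0$ completes the proof.

\begin{rem}
By Theorem \ref{Tolsa}(a) we obtain
\begin{equation}\label{quasi}
\ga^*(E)\le C\ga(E)\quad\text{for bounded Suslin sets}\ E\subset\C .
\end{equation}
Volberg \cite{Vo} proved that Lipschitz harmonic capacity in $\R^d$ is comparable to $\capa$ for the Riesz kernel $(x-y)/|x-y|^d$; see also \cite{DT}. So the analogue of {\rm(\ref{quasi})} holds for that capacity.
\end{rem}

\section{Bounded approximation by Cauchy transforms}

{\bf Assumptions: In this section and in Section 5.1, $E_1\subset E_2\subset\cdots$ are Suslin sets whose union $E$ is contained in $\DD$.}

\medskip

Let $\cI$ be the family of compact sets contained in some $E_j$, and put
$$
\cA=\{g\in L^\infty(\C):\ Dg\ \text{is a complex measure supported on a set of}\ \cI\}.
$$
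By Liouville's theorem, $g=g(\infty)+\cC(Dg)$ for $g\in\cA$. The space $\cA$ is an algebra. To see this, mollify $g,h\in\cA$. The measures $D(g_\ep h_\ep)=g_\ep Dh_\ep+h_\ep Dg_\ep$ have bounded total variation, so $D(gh)$ is a measure. It is supported in $\supp Dg\cup\supp Dh$.

Throughout this section $m_0$ is a finite positive measure such that
\begin{equation}\label{singular}
m_0|_K\perp\Hl|_K\quad\text{for every compact}\ K\subset E\ \text{contained in a Lipschitz graph}.
\end{equation}
Let $\cA'$ be the subalgebra of those $g\in\cA$ which are continuous off a compact set of $m_0$-measure zero. The constants below are absolute.

\begin{lem}\label{block}
For every open disc $\Delta$ there is $g\in\cA'$ with
$$
\supp Dg\subset\Delta,\qquad\|g\|_\infty\le C,\qquad g(\infty)=0,\qquad g'(\infty)=\ga(E\cap\Delta).
$$
\end{lem}
\emph{Proof:} By Theorem \ref{Tolsa}(a) there is an admissible measure $\mu$ on $E\cap\Delta$ with $\|\mu\|\gtrsim\ga(E\cap\Delta)$. After restricting $\mu$, we may assume that $\supp\mu\in\cI$.

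If the points of zero linear density carry half of $\mu$, we apply Egorov's theorem and then Theorem \ref{Tolsa}(b). This gives a continuous Cauchy transform.

Otherwise, by Theorem \ref{Tolsa}(c), half of $\mu$ is carried by countably many Lipschitz graphs. Since $\mu\ll\Hl$, this part is singular with respect to $m_0$ by (\ref{singular}). So there is a compact set $K\subset\supp\mu$ with $m_0(K)=0$ and $\mu(K)\ge\|\mu\|/4$. Then $\ga_+(K)\gtrsim\|\mu\|$ by Theorem \ref{Tolsa}(a).

In both cases we obtain a positive measure $\sigma$ in $\Delta$ with $\cC\sigma\in\cA'$, $|\cC\sigma|\le1$ and $\|\sigma\|\gtrsim\ga(E\cap\Delta)$. A multiple of $\cC\sigma$ has the required properties.

\medskip

The following theorem is a version of Vitushkin's scheme \cite{Vi}.

\begin{thm}\label{approx}
Let $|u|\le1$, let $u$ be analytic off $\overline\DD$, and let $u(\infty)=0$. Assume that
\begin{equation}\label{vit}
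|\langle Du,\phi\rangle|\le C_1r\|\nabla\phi\|_\infty\,\ga(E\cap\Delta)
\end{equation}
for every open disc $\Delta$ of radius $r$ and every $\phi\in C_c^\infty(\Delta)$. Then there are $g_n\in\cA'$ such that $\|g_n-u\|_{L^1(\C)}\to0$ and $\|g_n\|_\infty\le C_2$, where $C_2$ depends only on $C_1$.
\end{thm}
\emph{Proof:} Constants may depend on $C_1$. Fix $\de\in(0,1)$. Take a smooth partition of unity $\phi_i\in C_c^\infty(\Delta_i)$, where $\Delta_i=B(z_i,\de)$, $z_i\in\de\Z^2$ and $|\nabla\phi_i|\lesssim1/\de$. Let $c_i$ be the mean of $u$ on $\Delta_i$, and let $o_i\le1$ be the mean of $|u-c_i|$ on $\Delta_i$. Then $u=\sum_iu_i$, where
$$
u_i=\cC(\phi_iDu)=\phi_i(u-c_i)-\cC\big((u-c_i)D\phi_i\,dA\big)
$$
and only the discs meeting $\overline\DD$ contribute. From this formula,
\begin{equation}\label{ui}
\begin{aligned}
&\|u_i\|_\infty\lesssim1,&&\int_{5\Delta_i}|u_i|\,dA\lesssim\de^2o_i,\\
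&|\langle Du_i,1\rangle|\lesssim\de o_i,&&|\langle Du_i,z-z_i\rangle|\lesssim\de^2o_i .
\end{aligned}
\end{equation}
We shall construct $v_i\in\cA'$ with $\supp Dv_i\subset3\Delta_i$ such that
\begin{equation}\label{vi}
\|v_i\|_\infty\lesssim1,\qquad\int_{5\Delta_i}|v_i|\,dA\lesssim\de^2o_i^{1/3},\qquad u_i-v_i=O(|z|^{-3})\ \text{at infinity}.
\end{equation}

Put $t=\ga(E\cap3\Delta_i)$. If $t=0$, then $u_i=0$ by (\ref{vit}) and we take $v_i=0$. Otherwise let $g$ be the function of Lemma \ref{block} for $3\Delta_i$. Note that
$$
\langle Dg^2,1\rangle=0,\qquad\langle Dg^2,z-z_i\rangle=t^2,\qquad|\langle Dg,z-z_i\rangle|\lesssim\de t,
$$
the last by Lemma \ref{elem}. Let $L\ge1$ be a large absolute constant, fixed below. We consider two cases.

\medskip

{\bf Case 1:} $Lt\ge\de o_i^{1/3}$. Take $v_i=\lambda_1g+\lambda_2g^2$ with the same first two Laurent coefficients as $u_i$. By (\ref{ui}),
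$$
|\lambda_1|\lesssim\de o_i/t\lesssim o_i^{1/3},\qquad|\lambda_2|\lesssim\de^2o_i/t^2\lesssim o_i^{1/3},
$$
and (\ref{vi}) follows.

\medskip

{\bf Case 2:} $\rho:=Lt<\de o_i^{1/3}$. Take a second partition of unity $\chi_l$ of the same kind, for discs $B_l=B(w_l,\rho)$. We keep only the discs meeting $\Delta_i$, which lie in $3\Delta_i$. Put $\ga_l=\ga(E\cap B_l)\le t$, and let $h_l$ be the function of Lemma \ref{block} for $B_l$. By Lemma \ref{elem}(a) and bounded overlap, every set $I$ of indices satisfies
\begin{equation}\label{sum}
\sum_{l\in I}|h_l|\le C+C\rho^{-1}\sum_{l\in I}\ga_l ,
\end{equation}
with $C$ absolute.

If $\sum_l\ga_l>\rho$, we can choose $I$ with $\rho<\sum_{l\in I}\ga_l\le2\rho$. Testing the definition of $t$ on $\sum_{l\in I}h_l$ then gives $t>\rho/(3C)$. This is impossible if we fix $L>3C$. Hence $\sum_l\ga_l\le\rho$, and $\sum_l|h_l|\lesssim1$ by (\ref{sum}).

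Put $a_l=\langle Du,\phi_i\chi_l\rangle$. Since $\rho<\de$, (\ref{vit}) gives
$$
|a_l|\lesssim\ga_l,\qquad|\langle Du,\phi_i\chi_l(z-w_l)\rangle|\lesssim\rho\ga_l .
$$
Omitting the indices with $\ga_l=0$, we set $G=\sum_l(a_l/\ga_l)h_l$. Then $|G|\lesssim1$ and $\langle D(u_i-G),1\rangle=0$. By Lemma \ref{elem},
$$
|\langle D(u_i-G),z\rangle|\le\sum_l\Big|\Big\langle\phi_i\chi_lDu-\frac{a_l}{\ga_l}Dh_l,\ z-w_l\Big\rangle\Big|\lesssim\rho\sum_l\ga_l\lesssim t^2 .
$$
So for some $\lambda$ with $|\lambda|\lesssim1$, the function $v_i=G+\lambda g^2$ has the same first two Laurent coefficients as $u_i$. By Lemma \ref{elem}(b), $\int_{5\Delta_i}|v_i|\,dA\lesssim\de t\le\de^2o_i^{1/3}$. This proves (\ref{vi}).

\medskip

By (\ref{ui}), (\ref{vi}) and the mean value property, $|u_i-v_i|\lesssim o_i^{1/3}$ on the circle $\partial(4\Delta_i)$. The maximum principle gives
$$
|u_i(z)-v_i(z)|\lesssim o_i^{1/3}\de^3|z-z_i|^{-3}\quad\text{for}\ z\notin4\Delta_i .
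$$
Therefore $\sum_i|u_i-v_i|\lesssim1$ and
$$
\Big\|u-\sum_iv_i\Big\|_{L^1(\C)}\lesssim\sum_i\de^2o_i^{1/3}\lesssim\Big(\sum_i\de^2o_i\Big)^{1/3}.
$$
The right-hand side tends to $0$ with $\de$, by the continuity of translations in $L^1_{\rm loc}$. This completes the proof.

\section{The capacitability of analytic capacity}

\subsection{A dual extremal problem}

Put
$$
\ga_0=\sup\{|g'(\infty)|:\ g\in\cA,\ \|g\|_\infty\le1,\ g(\infty)=0\}.
$$
Clearly $\ga_0\le\lim_j\ga_c(E_j)$.

\begin{lem}\label{HB}
There are a positive measure $m$ on $\overline\DD$ with $\|m\|\le\ga_0$ and a complex measure $\eta$ on $\overline\DD$ with the following properties. Put $\psi=1+\cC\eta$, and write $\eta_v=D(v\psi)$ for $v\in L^\infty(\C)$.
\begin{enumerate}[(a)]
\item If $g\in\cA$, then $\eta_g$ is a measure and $|\eta_g|\le\|g\|_\infty m$.
\item If $g,v\in\cA$ and $g$ is continuous on an open set $W$, then $\eta_{gv}=g\,\eta_v$ on $W$.
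\end{enumerate}
\end{lem}
\emph{Proof:} By the maximum principle, a function of $\cA$ has the same norm in $L^\infty(\DD)$ as in $L^\infty(\C)$. The Hahn-Banach theorem gives a functional $\Lambda$ on $L^\infty(\DD)$, of norm at most $\ga_0$, such that $\Lambda(g)=g'(\infty)$ whenever $g\in\cA$ and $g(\infty)=0$.

Represent $\Lambda$ by a measure on the spectrum of $L^\infty(\DD)$. Let $m$ be the image of its variation under the natural map to $\overline\DD$. For $g\in\cA$, the formula $\int\phi\,d\lambda_g=\Lambda(\phi g)$, $\phi\in C(\overline\DD)$, defines a measure with $|\lambda_g|\le\|g\|_\infty m$. We take $\eta=\lambda_1$. Both assertions follow once we know that $\eta_g=\lambda_g$.

Let $\phi\in C_c^\infty(\C)$ and put
$$
H=g\,\cC(\phi\,dA)-\cC(g\phi\,dA).
$$
This function is bounded, vanishes at infinity, and satisfies $DH=\cC(\phi\,dA)\,Dg$. So $H\in\cA$, and
$$
\Lambda(H)=H'(\infty)=\int(g(\infty)-g)\phi\,dA .
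$$
On the other hand, $\cC(\phi\,dA)$ and $\cC(g\phi\,dA)$ are continuous, and Fubini's theorem gives
$$
\Lambda(H)=\int(-\cC\lambda_g+g\,\cC\eta)\phi\,dA .
$$
Hence $\cC\lambda_g=g\psi-g(\infty)$ almost everywhere. Applying $D$ completes the proof.

\medskip

Consider the Borel sets $R\subset E$ which are covered by countably many Lipschitz graphs and satisfy $m|_R\ll\Hl$. This class is closed under countable unions, so we may fix a member $R$ for which $m(R)$ is maximal. By maximality,
$$
m_0=m|_{\C\setminus R}
$$
satisfies (\ref{singular}). From now on $\cA'$ refers to this measure.

\begin{prop}\label{norm1}
Let $|f|\le1$, let $f$ be analytic off $\overline\DD$, and let $f(\infty)=0$. If all the powers $f^n$, $n\ge1$, satisfy {\rm(\ref{vit})} with the same constant $C_1$, then $|\eta_f|\le m$. In particular $|f'(\infty)|\le\ga_0$.
\end{prop}
\emph{Proof:} By Theorem \ref{approx}, each $v=f^n$ is the limit in $L^1$ of a sequence $v_l\in\cA'$ bounded by $C_2$. Then $v_l\psi\to v\psi$ in $L^1_{\rm loc}$. By Lemma \ref{HB}(a), $\eta_{v_l}\to\eta_v$ weakly as measures, and
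\begin{equation}\label{powers}
|\eta_{f^n}|\le C_2m\quad\text{for all}\ n\ge1 .
\end{equation}
We prove that $|\eta_f|\le m$ separately on $\C\setminus R$ and on $R$.

\medskip

{\bf Step 1: the set $\C\setminus R$.} Let $v=f^n$ with $n\ge0$, and let $g\in\cA'$. Apply Lemma \ref{HB}(b) to $g$ and $v_l$ (with $v_l=1$ if $n=0$), and let $l\to\infty$. We find that $\eta_{gv}=g\,\eta_v$ on an open set of full $m_0$-measure, and hence on $\C\setminus R$. We also find that $|\eta_{gv}|\le C\|g\|_\infty m$.

Now take $g=g_l$, where $g_l\in\cA'$ is a bounded sequence converging to $f$ in $L^1$. Passing to a subsequence, we may assume that $g_l$ converges weak-$*$ in $L^\infty(m_0)$ to some $\tilde f$. The measures $\eta_{g_lv}$ converge to $\eta_{fv}$ as distributions. Their densities with respect to $m$ are uniformly bounded, so they converge weak-$*$ in $L^\infty(m)$. Hence $\eta_{fv}=\tilde f\eta_v$ on $\C\setminus R$. By induction,
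$$
\eta_{f^n}=\tilde f^{\,n}\eta\quad\text{on}\ \C\setminus R,\qquad n\ge1 .
$$
In view of (\ref{powers}), $|\tilde f|\le1$ holds $|\eta|$-a.e.\ on $\C\setminus R$. Thus $|\eta_f|\le|\eta|\le m$ on this set.

\medskip

{\bf Step 2: the set $R$.} Up to an $m$-null set, $R$ is a countable union of sets $K\in\cI$, each contained in a Lipschitz graph $\Gamma$. Fix such a $K$ and write $m|_K=\omega\Hl|_K$.

We apply Lemma \ref{jump} to $\psi=1+\cC\eta$ and to $f\psi=\cC\eta_f$. Since $|f\psi|\le|\psi|$, we have $|(f\psi)_\pm|\le|\psi_\pm|$. Since $\eta_f\ll m$, it follows that
$$
|\eta_f|\le\frac{|\psi_+|+|\psi_-|}{2\pi}\,\Hl\quad\text{on}\ K .
$$
It remains to show that $|\psi_+|+|\psi_-|\le2\pi\omega$ at $\Hl$-almost every point of $K$.

Suppose not. Choosing from countable dense sets, we find distinct unimodular numbers $a,b$, a number $\sigma>0$ and a compact set $K'\subset K$ of positive length such that
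$$
2\pi\omega<|a\psi_+-b\psi_-|-\sigma(|\psi_+|+|\psi_-|)\quad\text{on}\ K' .
$$
Let $g$ be given by Lemma \ref{sides} for $K'$, $a$, $b$ and $\sigma$. Then $g\in\cA$ and $|g|\le1$. On a subset of $K'$ of positive length we have
$$
|(g\psi)_+-(g\psi)_-|=|g_+\psi_+-g_-\psi_-|>2\pi\omega .
$$
By Lemma \ref{jump}, this contradicts the inequality $|\eta_g|\le m$ of Lemma \ref{HB}(a).

\medskip

We have shown that $|\eta_f|\le m$. Since $\psi(\infty)=1$ and $f(\infty)=0$,
$$
|f'(\infty)|=|(f\psi)'(\infty)|=|\eta_f(\C)|\le\|m\|\le\ga_0 .
$$
This completes the proof.

\subsection{Capacitability and the Cauchy capacity}

We can now prove the main result.

\begin{thm}\label{main}
Let $E_1\subset E_2\subset\cdots$ be Suslin sets in $\C$ with bounded union $E$. Then
$$
\ga^*(E)=\ga(E)=\ga_c(E)=\lim_{j\to\infty}\ga_c(E_j).
$$
In particular, every bounded Suslin set is capacitable, and $\ga(K)=\ga_c(K)$ for every compact set $K$.
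\end{thm}
\emph{Proof:} By scaling we may assume that $E\subset\DD$. Each of the four quantities is at least as large as the next, and the last is at least $\ga_0$. So it suffices to show that $\ga^*(E)\le\ga_0$.

Enumerate as $\overline B_1,\overline B_2,\dots$ the closed discs with rational centre and radius. By (\ref{quasi}) there are open sets $V_{i,l}\supset E\cap\overline B_i$ with $\ga(V_{i,l})\le C\ga(E\cap\overline B_i)+1/l$. The open sets
$$
U_j=\DD\cap\bigcap_{i,l\le j}\big(V_{i,l}\cup(\C\setminus\overline B_i)\big)
$$
decrease and contain $E$. They satisfy
\begin{equation}\label{local}
\lim_{j\to\infty}\ga(U_j\cap\overline B_i)\le C\ga(E\cap\overline B_i)\quad\text{for every}\ i .
\end{equation}

Choose $f_j$, analytic off a compact subset of $U_j$, with $|f_j|\le1$, $f_j(\infty)=0$, and $f_j'(\infty)$ real and at least $\ga^*(E)-1/j$. These properties are kept if $f_j$ is replaced by a finite convex combination of $f_j,f_{j+1},\dots$. By Mazur's lemma in $L^2(2\DD)$ and Montel's theorem, we may therefore assume, along a subsequence, that $f_j\to f$ almost everywhere and locally uniformly off $\overline\DD$. Then $|f|\le1$, $f(\infty)=0$ and $f'(\infty)\ge\ga^*(E)$.

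Let $\Delta$ be an open disc of radius $r$ and let $\phi\in C_c^\infty(\Delta)$. Choose $i$ with $\supp\phi\subset\overline B_i\subset\Delta$. For every $n\ge1$, Lemma \ref{elem}(c) gives
$$
|\langle D(f_j^n),\phi\rangle|\le Cr\|\nabla\phi\|_\infty\,\ga(U_j\cap\overline B_i).
$$
Letting $j\to\infty$ and using (\ref{local}), we see that $f^n$ satisfies (\ref{vit}) with an absolute constant. Proposition \ref{norm1} now gives $\ga^*(E)\le|f'(\infty)|\le\ga_0$, and the proof is complete.

\begin{cor}\label{choquet}
If $Y_1\subset Y_2\subset\cdots$ are arbitrary sets with bounded union $Y$, then $\ga^*(Y)=\lim_j\ga^*(Y_j)$. Hence $\ga^*$ is a Choquet capacity on every closed disc. In particular, if compact sets $K_j$ increase to a compact set $K$, then $\ga(K_j)\to\ga(K)$.
\end{cor}
\emph{Proof:} Choose $G_\de$ sets $G_j\supset Y_j$, all contained in a fixed disc, with $\ga^*(G_j)=\ga^*(Y_j)$. The sets $E_j=\bigcap_{i\ge j}G_i$ are Borel and increasing, and $Y_j\subset E_j\subset G_j$. By Theorem \ref{main},
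$$
\ga^*(Y)\le\ga^*\Big(\bigcup_jE_j\Big)=\lim_j\ga_c(E_j)\le\lim_j\ga^*(Y_j).
$$
The reverse inequality is trivial. Continuity along decreasing sequences of compact sets follows from the definition of $\ga^*$. The last assertion follows because compact sets are capacitable.

\begin{rem}
If $E$ is compact, then one can take for $f$ an extremal function for $\ga(E)$, and {\rm(\ref{vit})} is immediate from Lemma \ref{elem}. So Section 3 is needed only for question {\rm(A)} and for increasing unions which are not compact. Sections 4 and 5 use the fact that products of analytic functions are analytic, and we do not know whether the constant in Theorem \ref{outer} can be removed for Lipschitz harmonic capacity. Our arguments do not decide whether $\ga$ is subadditive.
\end{rem}

\end{document}
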